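# The risk of the log-concave maximum likelihood estimator at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the risk of the univariate log-concave maximum likelihood estimator, up to universal constants, at every log-concave density $f$ and every sample size $n$. In squared Hellinger, Kullback–Leibler and likelihood-ratio loss it is of order $K_n(f)/n$, where $K_n(f)$ is $\log n$ plus an explicit count of dyadic intervals. Consequently the worst-case risk over densities with $k$ log-affine pieces is of exact order $\min\{\frac kn\log(e+n/k^5),\,n^{-4/5}\}$. We prove an oracle inequality with this optimal remainder and with an arbitrarily small multiple of the Hellinger approximation error. This improves both terms of the oracle inequality of Kim, Guntuboyina and Samworth.

## 1. Introduction

Let $\mathcal F$ be the class of upper semi-continuous log-concave densities on $\mathbb R$. Let $\mathcal F^k$ be the subclass whose logarithms have at most $k$ affine pieces on their support. For an i.i.d. sample $X_1,\dots,X_n$ from a density, with $n\ge2$, let $\hat f_n$ be the maximum likelihood estimator (MLE) over $\mathcal F$. Almost surely it exists, is supported on $[\min_i X_i,\max_i X_i]$, and is positive and continuous there [8].

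Write $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$, $\mathrm{KL}(f,g)=\int f\log(f/g)$, and
$$\Lambda_n(f)=\sum_{i=1}^n\log\frac{\hat f_n(X_i)}{f(X_i)},\qquad d_X^2(\hat f_n,f)=\frac{\Lambda_n(f)}n .$$
For a sample from $f\in\mathcal F$, almost surely ([9, Remark 2.3]; see [11]),
$$H^2(\hat f_n,f)\le \mathrm{KL}(\hat f_n,f)\le d_X^2(\hat f_n,f).\tag{1}$$
Throughout, $c$ and $C$ are positive universal constants that may change between occurrences.

### 1.1 Best previous results

Kim and Samworth [12] proved that the minimax squared Hellinger risk over $\mathcal F$ is of order $n^{-4/5}$, and that the MLE attains it. Kim, Guntuboyina and Samworth [11] proved that for $f_0\in\mathcal F$ and $k\le n$,
$$\mathbb E_{f_0}d_X^2(\hat f_n,f_0)\le \frac{Ck}{n}\log^{5/4}\frac{en}{k}+\inf_{f\in\mathcal F^k}\mathrm{KL}(f_0,f).\tag{2}$$
This is the published form; the 2016 preprint has $\log^{5/4}n$. To my knowledge (2) is the best available adaptation bound for these losses; see the surveys [15].

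There are several related results.

- For $k=1$, the KL term in (2) can be replaced by a Hellinger term [11, 10].
- Feng, Guntuboyina, Kim and Samworth [10] extended (2) to dimensions two and three, with higher powers of the logarithm.
- Baraud and Birgé [2] obtained a Hellinger oracle inequality for their $\rho$-estimator, with remainder $\frac kn\log^3(en/k)$.
- In Gaussian convex regression, Bellec [4] obtained the remainder $\frac kn\log(en/k)$, and Chatterjee [7] characterised the error of least squares through localised Gaussian widths. As noted in [10], these projection arguments do not apply to the log-concave MLE.

### 1.2 New results

Let $f=e^\phi\in\mathcal F$ have distribution function $F$ and quantile function $Q$. Let $\kappa=-\phi''$, a nonnegative measure on the interior of the support. Define a measure on $(0,1)$ by
$$\nu(V)=\int_{Q(V)}\frac{\kappa(dx)}{f(x)} .$$
Let $\mathcal D$ consist of the dyadic intervals $[i2^{-j},(i+1)2^{-j})$ with $j\ge2$ and $1\le i\le 2^j-2$. For real $t\ge2$ put
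$$\mathcal A_t=\{I\in\mathcal D:\ t|I|^3\nu(I)^2\ge1\},\qquad K_t(f)=\log t+\#\mathcal A_t .$$
Thus $I\in\mathcal A_n$ when the local nonlinearity $|I|\nu(I)$ of $\phi$ is at least the local noise level $(n|I|)^{-1/2}$.

**Theorem 1.** For every $f\in\mathcal F$ and $n\ge2$,
$$c\,\frac{K_n(f)}n\le \mathbb E_fH^2(\hat f_n,f)\le\mathbb E_f\mathrm{KL}(\hat f_n,f)\le\mathbb E_fd_X^2(\hat f_n,f)\le C\,\frac{K_n(f)}n.\tag{3}$$
Moreover,
$$\mathbb E_f e^{c\Lambda_n(f)}\le e^{CK_n(f)},\tag{4}$$
$$\mathbb P_f\{nH^2(\hat f_n,f)\le cK_n(f)\}\le Ce^{-cK_n(f)}.\tag{5}$$

In particular, the squared Hellinger risk is at least $c(\log n)/n$ at every log-concave density. By contrast, the total variation risk can be parametric [11].

**Theorem 2.** For $n\ge2$ and $k\ge1$ let
$$\rho_{n,k}=\min\Big\{\frac kn\log\Big(e+\frac n{k^5}\Big),\ n^{-4/5}\Big\}.$$

(a) Let $f_0\in\mathcal F$ and $\Delta_k=\inf_{f\in\mathcal F^k}H^2(f_0,f)$. Then
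$$\mathbb E_{f_0}d_X^2(\hat f_n,f_0)\le C\big(\rho_{n,k}+\rho_{n,k}^{4/5}\Delta_k^{1/5}\big).$$
Consequently, for every $\varepsilon\in(0,1]$,
$$\mathbb E_{f_0}d_X^2(\hat f_n,f_0)\le\inf_{k\ge1}\Big\{C\varepsilon^{-1/4}\rho_{n,k}+\varepsilon\inf_{f\in\mathcal F^k}H^2(f_0,f)\Big\}.\tag{6}$$

(b) The remainder is optimal for all $n$ and $k$:
$$\sup_{f\in\mathcal F^k}\mathbb E_fH^2(\hat f_n,f)\ge c\rho_{n,k}.$$

(c) For every density $p$, log-concave or not,
$$\mathbb E_pH^2(\hat f_n,p)\le C\inf_{f\in\mathcal F}\Big\{\frac{K_n(f)}n+\mathrm{KL}(p,f)\Big\}\le C\inf_{k\ge1}\Big\{\rho_{n,k}+\inf_{f\in\mathcal F^k}\mathrm{KL}(p,f)\Big\}.$$

Compared with (2), inequality (6) lowers the power of the logarithm from $5/4$ to $1$, and its argument from $en/k$ to $e+n/k^5$. It also replaces KL by any fixed multiple of $H^2$, with no condition on supports.

Theorem 1 also identifies the densities at which the MLE beats the minimax rate.

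**Corollary 3.** For $f=e^\phi\in\mathcal F$ let $\Omega(f)=\int_{\{f>0\}} f^{1/5}|\phi''|^{2/5}$, where $\phi''$ now denotes the almost-everywhere second derivative. Then
$$c\,\Omega(f)\le\liminf_{n\to\infty} n^{4/5}\mathbb E_fH^2(\hat f_n,f)\le\limsup_{n\to\infty} n^{4/5}\mathbb E_fd_X^2(\hat f_n,f)\le C\,\Omega(f).$$
Hence the risk at $f$ is $o(n^{-4/5})$ if and only if $\phi''=0$ almost everywhere on the support.

All results are univariate, and the lower bounds concern the MLE rather than arbitrary estimators.

**Method.** We use no metric entropy. We partition the line into cells on which $\phi$ is affine up to the noise level. On each cell $\log(\hat f_n/f)$ is nearly concave, so its variation is controlled by the local Hellinger error. For the lower bound, each interval of $\mathcal A_n$ supplies one perturbation of $\phi$ that preserves concavity.

The plan is inspired by the cap coverings of Bárány and Larman [3] and the adaptive partitions of Birman and Solomjak [5]. Pointwise control of a concave function by its Hellinger error is also used in [11]. The integrand of $\Omega$ agrees with the pointwise limit theory of [1].

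## 2. Deterministic preliminaries

Fix $f\in\mathcal F$. Put $J=f\circ Q$ and $\tau(u)=\min(u,1-u)$. Then $Q'=1/J$, and the one-sided derivatives satisfy $J'=\phi'\circ Q$. So $J$ is positive and concave on $(0,1)$, as observed by Bobkov [6], and $\nu=-dJ'/J$. Positivity and concavity give
$$\frac{J(v)}{J(u)}\le\max\Big\{\frac vu,\frac{1-v}{1-u}\Big\},\qquad J(u)\ge\tau(u)\|f\|_\infty,\qquad -\frac1{1-u}\le\frac{J'(u\pm)}{J(u)}\le\frac1u.\tag{7}$$
Since $\nu=-d(J'/J)-(J'/J)^2du$, it follows that
$$\nu([a,b])\le\frac1a+\frac1{1-b}\qquad(0<a\le b<1).\tag{8}$$

For $I=[z,z+r)\in\mathcal D$ define
$$I^\circ=[z-r/4,\ z+5r/4),\qquad I^*=[z-r/2,\ z+3r/2),\qquad\beta_I=|I|\nu(I^*).$$
The interval $I^*$ is at distance at least $r/2$ from $\{0,1\}$, and it is the union of four members of $\mathcal D$ of length $r/2$. By (7) and (8),
$$|I|\nu(I)\le2,\qquad\beta_I\le4,\qquad\sup_{I^*}J\le5\inf_{I^*}J.\tag{9}$$

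Call the maximal members of $\mathcal D$ *roots*. They are $[r,2r)$ and $[1-2r,1-r)$ for $r=1/4,1/8,\dots$, and they partition $(0,1)$. For fixed $\gamma>0$ and $t\ge2$,
$$\sum_{V\text{ root}}\min\{1,(t|V|)^\gamma\}\le C_\gamma\log t.\tag{10}$$

**Lemma 4.** Let $t\ge2$ and $\lambda\ge1$.

(a) At most $\min\{1/r,\,4(tr)^{1/4}\}$ members of $\mathcal A_t$ have length $r$.

(b) $K_t(f)\le Ct^{1/5}$. If $f\in\mathcal F^k$, then also $K_t(f)\le Ck\log(e+t/k^5)$.

(c) $K_t(f)\le K_{\lambda t}(f)\le C\lambda^{1/5}K_t(f)$.

*Proof.* (a) The bound $1/r$ is trivial. Put $a=(tr^5)^{1/4}$. At most $2a/r$ members of $\mathcal D$ of length $r$ are not contained in $[a,1-a]$. By (8), at most $2(tr^3)^{1/2}/a$ members of $\mathcal A_t$ of length $r$ are contained in it. Both numbers equal $2(tr)^{1/4}$.

(b) For the first bound, sum (a) over dyadic $r$, splitting at $r=t^{-1/5}$.

If $f\in\mathcal F^k$, then $\nu$ is carried by at most $k-1$ points, so each length contributes at most $k$. By (a), the lengths $r\ge1/k$ and $r\le k^4/t$ contribute at most $Ck$ in total. At most $1+\log_2^+(t/k^5)$ lengths remain. Finally, $\log t\le\log(e+t/k^5)+5\log k$.

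(c) The first inequality is clear. Every member of $\mathcal A_{\lambda t}\setminus\mathcal A_t$ lies in a maximal member $V$ of $\mathcal D\setminus\mathcal A_t$. Such a $V$ is a root or a child of a member of $\mathcal A_t$, and
$$y_V:=t|V|^3\nu(V)^2\le\min\{1,4t|V|\}.$$
By additivity of $\nu$, at most $\min\{2^\ell,(\lambda y_V)^{1/2}2^{-3\ell/2}\}$ members of $\mathcal A_{\lambda t}$ inside $V$ have length $2^{-\ell}|V|$. The sum over $\ell\ge0$ is at most $C(\lambda y_V)^{1/5}$. Now sum over $V$, using (10). ∎

## 3. The upper bound

In this section and the next, the sample is from $f$. We abbreviate $\hat f=\hat f_n$, $K=K_n(f)$, $\Lambda=\Lambda_n(f)$ and $H=H(\hat f,f)$. The variables $U_i=F(X_i)$ are uniform. On $(0,1)$ define
$$\mu=\sum_{i=1}^n\delta_{U_i}-n\,du,\qquad g=\log(\hat f/f)\circ Q,\qquad s=e^{g/2}-1,\qquad w=\max(g,-2).$$
Then $\int s^2=H^2$ and $\int(1+s)^2=1$, so $2\int s=-H^2$. The function $w$ is bounded and satisfies $g\le w\le2s$. This gives a truncated form of the standard basic inequality (compare [17]):
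$$\Lambda+nH^2\le\int w\,d\mu.\tag{11}$$

### 3.1 The height of the MLE

The following is a quantitative version of an argument of Pal, Woodroofe and Meyer [14].

**Lemma 5.** There is an event $E$ on which $\|\hat f\|_\infty\le C\|f\|_\infty$, such that $\mathbb P(E^c)\le e^{-n}$ and $\mathbb E[e^{\Lambda/16}\mathbf 1_{E^c}]\le1$.

*Proof.* Let $M=\|\hat f\|_\infty=\hat f(x_0)$ and $B=M/\|f\|_\infty$. If $\hat f(x)=Me^{-y}$, log-concavity gives
$$1\ge M|x-x_0|\int_0^1e^{-yv}dv\ge \frac{M|x-x_0|}{1+y}.$$
Hence $\log\hat f(x)\le\log M+1-B|F(x)-F(x_0)|$. Put
$$A=\min_v\frac1n\sum_i|U_i-v|,\qquad T=\sum_i\log\frac1{\tau(U_i)},\qquad Y=n\log\frac1A+T.$$
Using $f(X_i)\ge\tau(U_i)\|f\|_\infty$, we obtain
$$0\le\Lambda\le n(\log B+1-BA)+T=Y-n\{BA-1-\log(BA)\}\le Y.\tag{12}$$

The minimum defining $A$ is attained at a sample point. So the arithmetic–geometric mean inequality gives
$$1\ge A\ge\tfrac12\min_j\prod_{i\ne j}|U_i-U_j|^{1/(n-1)}.$$
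Since $\mathbb E|U_1-v|^{-1/2}\le2\sqrt2$ for all $v$, we get $\mathbb EA^{-n/4}\le\mathbb EA^{-(n-1)/2}\le n4^{n-1}$. Also $\mathbb Ee^{T/2}=(2\sqrt2)^n$. By Cauchy–Schwarz, $\mathbb Ee^{Y/8}\le e^{C_0n}$ for a universal $C_0\ge1$.

Take $E=\{Y\le16C_0n\}$. On $E$ we have $A\ge e^{-16C_0}$, and (12) bounds $BA$, so $B\le C$. Markov's inequality gives $\mathbb P(E^c)\le e^{-C_0n}$. Finally, $e^{\Lambda/16}\mathbf 1_{E^c}\le e^{Y/8-C_0n}$. ∎

### 3.2 A local variation bound

For $I\in\mathcal D$ put
$$a_I=\Big(\frac1{|I|}\int_{I^\circ}s^2\Big)^{1/2},\qquad\|w\|_I=\sup_I|w|+\operatorname{TV}_I(w),$$
where $\operatorname{TV}_I$ is the total variation of a function on $I$.

**Lemma 6.** On $E$, every $I\in\mathcal D$ satisfies $\|w\|_I\le C\log(1+a_I+\beta_I)$.

*Proof.* Write $I=[z,z+r)$, $a=a_I$ and $\beta=\beta_I$. Take a supporting line of $\phi$ at $Q(z)$. Subtract it from $\log\hat f$ and from $\phi$, compose with $Q$, and call the results $G$ and $\omega$. Then $g=G-\omega$, and $G$ is concave in the variable $x=Q(u)$.

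The slope of $\phi$ varies by at most $\nu(I^*)\sup_{I^*}J$ on $Q(I^\circ)$, an interval of length at most $3r/(2\inf_{I^*}J)$. By (9),
$$\sup_{I^\circ}|\omega|\le8\beta\le32,\qquad\operatorname{TV}_I(\omega)\le8\beta.$$

*Case $a\le1/4$.* In the three intervals
$$[z-r/4,z),\qquad[z+r/4,z+r/2),\qquad[z+r,z+5r/4)$$
choose points $u_1,u_2,u_3$ with $|s(u_j)|\le2a\le1/2$. Then $|g(u_j)|\le8a$, so $|G(u_j)|\le\eta:=8(a+\beta)$.

By (9), the ratio of the two gaps between the points $Q(u_j)$ lies in $[1/20,20]$. Concavity gives $G\ge-\eta$ on $[u_1,u_3]$. Extending each of the two chords past $Q(u_2)$ gives $G\le41\eta$ there. As $G$ is unimodal, $\|G\|_I\le C\eta$. Hence $\|w\|_I\le\|g\|_I\le C(a+\beta)$. This suffices because $a+\beta\le5$.

*Case $a>1/4$.* Fix $u\in I$ such that $x=Q(u)$ has $\hat f(x)>0$. Let $\hat F$ be the distribution function of $\hat f$. Suppose $\hat F(x)\le1/2$ and put $x'=Q(u+r/4)$. If $\hat F(x)>1/2$, the argument is symmetric, with $Q(u-r/4)$.

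Applying (7) to $\hat f$ shows that $\hat f(y)\ge\hat f(x)/4$ whenever $y\ge x$ and $\hat F(y)\le3/4$. Thus
$$\int_x^{x'}\hat f\ge\tfrac14\min\{1,(x'-x)\hat f(x)\}.$$
By (7) and (9),
$$\frac r{20J(u)}\le x'-x\le\frac{5r}{4J(u)}\le\frac5{4\|f\|_\infty}.$$
So $(x'-x)\hat f(x)\le C$ on $E$, and therefore
$$re^{g(u)}\le20(x'-x)\hat f(x)\le C\int_x^{x'}\hat f\le C\int_{I^\circ}(1+s)^2\le Cr(1+a)^2.$$

It follows that the unimodal function $\tilde G=\max(G,-34)$ satisfies $\|\tilde G\|_I\le C\log(1+a)$. Since $w=\max(\tilde G-\omega,-2)$ on $I$, the same bound holds for $w$. ∎

### 3.3 The partition

Fix $\lambda\ge1$ and set $t=\lambda n$. The upper bound uses $\lambda=1$, and the lower bound will use a large $\lambda$. Constants do not depend on $\lambda$ unless indicated.

Call $I\in\mathcal D$ *heavy* if $t|I|^3\nu(I^*)^2\ge128$. If $I$ is heavy, one of the four quarters of $I^*$ belongs to $\mathcal A_t$. Each member of $\mathcal A_t$ is such a quarter for at most two intervals $I$. In particular, there are finitely many heavy intervals.

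Let $\mathcal P$ be the set of maximal non-heavy members of $\mathcal D$, called *cells*. The cells partition $(0,1)$, and each is a root or a child of a heavy interval. They have three further properties.

- **(P1)** At most $4\,\#\mathcal A_t$ cells are not roots.
- **(P2)** At most $2+16(tr)^{1/4}$ cells have length $r$.
- **(P3)** Each point belongs to $I^\circ$ for at most eight cells $I$.

Properties (P1) and (P2) follow from the count above and Lemma 4(a).

For (P3), suppose cells $I,V$ satisfy $I^\circ\cap V^\circ\ne\emptyset$ and $|V|\le|I|/16$. Let $V'$ be the dyadic parent of $V$. Then $(V')^*$ meets $I^\circ$ and has length at most $|I|/4$, so it lies in $I^*$. Hence $V'\in\mathcal D$, and $V'$ is heavy by maximality of $V$. This makes $I$ heavy, a contradiction. So at most four lengths occur at a given point, each at most twice.

Put $m_I=n|I|$. Every cell satisfies $m_I\beta_I^2\le\lambda^{-1}\min\{128,16t|I|\}$. By (P1), (10) and Lemma 4(c),
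$$R:=\sum_{I\in\mathcal P}m_I\beta_I^2\le C\lambda^{-1}K_t(f)\le C\lambda^{-4/5}K.\tag{13}$$

### 3.4 The noise

Let $D_I$ be the supremum of $|\mu(V)|$ over the initial subintervals $V$ of $I$, including $I$ itself. With $h(y)=(1+y)\log(1+y)-y$, define
$$Z_I=m_Ih(D_I/m_I)=\sup_{\theta\ge0}\{\theta D_I-m_I(e^\theta-1-\theta)\},\qquad Z_I'=Z_I\mathbf 1\{D_I>m_I\}.$$
Set $S=\sum_{I\in\mathcal P}Z_I$ and $S'=\sum_{I\in\mathcal P}Z_I'$.

**Lemma 7.** $\mathbb Ee^{S/4}\le\exp(C\lambda^{1/5}K)$ and $\mathbb Ee^{S'/4}\le\exp(C\lambda^{1/4})$.

*Proof.* First replace the sample by a Poisson process of intensity $n$ on $(0,1)$. The cells are then independent. Doob's inequality, applied to exponentials of the centred counting process with both signs, gives $\mathbb P(Z_I\ge x)\le2e^{-x}$. Hence $\mathbb Ee^{Z_I/2}\le3$ and $\mathbb Ee^{3Z_I/4}\le7$.

Suppose $m_I\le1$. If $I$ contains no point, then $Z_I\le m_I$. It contains a point with probability at most $m_I$. By Hölder's inequality,
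$$\mathbb Ee^{Z_I/2}\le e^{m_I/2}+7^{2/3}m_I^{1/3}.$$
For any $m_I$, the inequality $D_I>m_I$ forces $Z_I>m_I/3$, so the tail bound gives $\mathbb Ee^{Z_I'/2}\le1+4e^{-m_I/6}$. Altogether,
$$\log\mathbb Ee^{Z_I/2}\le C\min\{1,m_I^{1/3}\},\qquad\log\mathbb Ee^{Z_I'/2}\le C\min\{m_I^{1/3},e^{-m_I/6}\}.$$
The first bounds sum to at most $C\lambda^{1/5}K$, by (P1), (10) and Lemma 4(c). The second bounds sum to at most $C\lambda^{1/4}$, by (P2).

The actual sample is the Poisson process conditioned to have $n$ points. Restrict both processes to one half of $(0,1)$. At a configuration with $j$ points, their likelihood ratio is
$$\frac{\mathbb P\{\mathrm{Poi}(n/2)=n-j\}}{\mathbb P\{\mathrm{Poi}(n)=n\}}\le C,$$
by Stirling's formula. Each cell lies in one of the two halves. Split $S$ and $S'$ accordingly and apply Cauchy–Schwarz. ∎

### 3.5 The main inequality

**Proposition 8.** On $E$,
$$\Lambda+\tfrac12nH^2\le C\Big\{\sqrt{S\,(nH^2+R)}+S'+R\Big\}.\tag{14}$$

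*Proof.* Integration by parts gives $|\int_Iw\,d\mu|\le D_I\|w\|_I$. Put $y_I=a_I+\beta_I$. By (11), Lemma 6 and (P3), there is a universal $C_1\ge1$ such that
$$\Lambda+nH^2\le C_1\sum_{I\in\mathcal P}D_I\log(1+y_I),\qquad\sum_{I\in\mathcal P}m_Iy_I^2\le16nH^2+2R.$$

If $D_I\le m_I$, then $D_I^2\le3m_IZ_I$, because $h(y)\ge y^2/3$ on $[0,1]$. By Cauchy–Schwarz, these cells contribute at most $C_1\sqrt{3S(16nH^2+2R)}$.

For the other cells, take $\theta=\delta\log(1+y_I)$ in the definition of $Z_I$, where $\delta=1/(16C_1)$. We have
$$e^\theta-1-\theta\le\delta^2\{y_I-\log(1+y_I)\}\le\delta^2y_I^2/2,$$
and hence $D_I\log(1+y_I)\le Z_I/\delta+\delta m_Iy_I^2/2$. These cells contribute at most $16C_1^2S'+\frac12nH^2+R/16$. ∎

*Proof of (4) and the upper bound in (3).* Take $\lambda=1$. Apply the arithmetic–geometric mean inequality to the square root in (14), and use $S'\le S$ and (13). This gives $\Lambda\le C(S+K)$ on $E$. Lemmas 5 and 7 now give (4), since $K\ge\log2$. Jensen's inequality gives $\mathbb E\Lambda\le CK$. ∎

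## 4. The lower bound

We use the lower-tail form of Talagrand's inequality [16, 13]. Let $\mathcal B$ be a finite class of functions on $(0,1)$ with $|b|\le L$ and $n\int b^2\le v$ for all $b\in\mathcal B$. Then $W=\max_{b\in\mathcal B}\int b\,d\mu$ satisfies
$$\mathbb P(W\le\mathbb EW-x)\le\exp\Big(-\frac{cx^2}{v+L\,\mathbb EW+Lx}\Big)\qquad(x>0).\tag{15}$$

**Proposition 9.** There is a universal $c_1>0$ such that $\mathbb P(\Lambda<c_1K)\le Ce^{-cK}$.

*Proof.* We construct two families of nonpositive perturbations of $\phi$.

*Step 1: bumps.* For $I\in\mathcal A_n$ put $\alpha_I=(n|I|^3)^{1/2}\nu(I)\ge1$. By (9), $m_I\ge1/4$. Let $[x_-,x_+]$ be the closure of $Q(I^*)$. Define
$$\psi_I(x)=-\frac1{\alpha_I}\int_{Q(I)}\frac{(\min(x,y)-x_-)(x_+-\max(x,y))}{x_+-x_-}\,\kappa(dy)$$
for $x\in[x_-,x_+]$, and $\psi_I=0$ elsewhere.

As a function of $x$, the kernel is a tent whose second derivative is $-\delta_y$ plus positive masses at $x_\pm$. So, as measures,
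$$\psi_I''\le\alpha_I^{-1}\kappa|_{Q(I)}.\tag{16}$$

Write $J_I=\inf_{I^*}J$. By (9), $\kappa(Q(I))$ is comparable to $J_I\nu(I)$. The kernel is at most $C|I|/J_I$, and it is at least $c|I|/J_I$ when $x,y\in Q(I)$. Thus
$$c\,m_I^{-1/2}\mathbf 1_I\le|\psi_I\circ Q|\le C\,m_I^{-1/2}\mathbf 1_{I^*}.\tag{17}$$

*Step 2: hinges.* For $r=2^{-j}\in[1/n,1/2]$ define the concave function
$$\psi_r(x)=-\frac{J(r)}{r\sqrt{nr}}\,(Q(r)-x)_+.$$
By (7), $1/2\le J(r)/J(v)\le r/v$ for $v\le r$. Integrating $Q'=1/J$ gives
$$\frac{r-u}{2r}\le\sqrt{nr}\,|\psi_r(Q(u))|\le\log\frac ru\qquad(0<u\le r).\tag{18}$$

*Step 3: concavity.* List the bumps and hinges as $\psi_1,\dots,\psi_N$. Their number $N=\#\mathcal A_n+\lfloor\log_2n\rfloor$ is comparable to $K$. For $\sigma\in\{0,1\}^N$ put $\psi_\sigma=\sum_j\sigma_j\psi_j$.

The members of $\mathcal A_n$ containing a given point $u$ form a finite chain. Along it, $\alpha_I$ is multiplied by at least $2^{3/2}$ at each step from an interval to a larger one. Hence
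$$\sum_{I\in\mathcal A_n:\,u\in I}\alpha_I^{-1}\le(1-2^{-3/2})^{-1}<2.$$
By (16), $\phi+\varepsilon\psi_\sigma$ is concave for every $\sigma$ and every $\varepsilon\in(0,1/2]$.

*Step 4: sizes.* Put $u_0=1/(8n)$ and
$$b_j=(\psi_j\circ Q)\mathbf 1_{[u_0,1)},\qquad b_\sigma=\sum_j\sigma_jb_j,\qquad\Phi=\sum_j|b_j|.$$
The truncation does not affect the bumps, because $|I|\ge1/(4n)$ for $I\in\mathcal A_n$. By (17) and (18), each $b_j$ vanishes on a set of measure at least $1/2$, and $c\le n\int b_j^2\le C$.

A point lies in $I^*$ for at most two intervals $I$ of each length. Summing a geometric series shows that the bumps contribute at most
$$C\max\{m_I^{-1/2}:I\in\mathcal A_n,\ u\in I^*\}$$
to $\Phi(u)$. This function is bounded, and the integral of its square is at most $C\,\#\mathcal A_n/n$. By (18), the hinges contribute at most $C(nu)^{-1/2}\mathbf 1\{u\ge u_0\}$. Therefore
$$\Phi\le C,\qquad n\int\Phi^2\le CK.\tag{19}$$
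For $u<u_0$, (18) gives $|\psi_\sigma(Q(u))|\le C\log(1/(nu))$.

*Step 5: likelihood gain.* Let $\xi_j=\int b_j\,d\mu$. Since $b_j$ vanishes on half of $(0,1)$, we have $(\int b_j)^2\le\frac12\int b_j^2$. So $c\le\mathbb E\xi_j^2\le C$. As $b_j$ is bounded, also $\mathbb E\xi_j^4\le C$. Hölder's inequality gives
$$\mathbb E(\xi_j)_+=\tfrac12\mathbb E|\xi_j|\ge\frac{(\mathbb E\xi_j^2)^{3/2}}{2(\mathbb E\xi_j^4)^{1/2}}\ge c.$$
Thus $W=\max_\sigma\int b_\sigma\,d\mu=\sum_j(\xi_j)_+$ has mean comparable to $K$. By (15) and (19), there is a universal $c_2>0$ with $\mathbb P(W<c_2K)\le e^{-cK}$.

Let $T_0=\sum_{i:U_i<u_0}\log(1/(nU_i))$. Direct integration gives $\mathbb Ee^{T_0/2}\le(1+1/n)^n\le e$.

Take $\sigma$ attaining $W$, and compare $\hat f$ with the log-concave density proportional to $fe^{\varepsilon\psi_\sigma}$. We have $\psi_\sigma\circ Q\le b_\sigma\le0$, and $e^y\le1+y+y^2/2$ for $y\le0$. Hence
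$$\Lambda\ge\varepsilon\sum_i\psi_\sigma(X_i)-n\log\int fe^{\varepsilon\psi_\sigma}\ge\varepsilon\,(W-CT_0-C\varepsilon K).$$
Fix a universal $\varepsilon\le1/2$ with $C\varepsilon\le c_2/4$. By Markov's inequality, $CT_0\le c_2K/4$ except with probability $Ce^{-cK}$. The proposition follows with $c_1=\varepsilon c_2/2$. ∎

*Proof of (5) and the lower bound in (3).* By Lemmas 4(b), 5 and 7 and Proposition 9, outside an event of probability at most $C_\lambda e^{-c_\lambda K}$, the event $E$ occurs and
$$\Lambda\ge c_1K,\qquad S\le C\lambda^{1/5}K,\qquad S'\le\lambda^{-1}K.$$
Suppose that in addition $nH^2\le\lambda^{-4/5}K$. Then (13) and (14) give
$$c_1K\le C\big(\lambda^{-3/10}+\lambda^{-1}+\lambda^{-4/5}\big)K.$$
This is false when $\lambda$ is a sufficiently large universal constant. Fixing such a $\lambda$ proves (5).

Inequality (5) gives the lower bound in (3) when $K$ exceeds a universal constant. For bounded $K$, note that $\hat f$ vanishes outside the range of the data, so
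$$\mathbb EH^2\ge\mathbb E\big[\min_iU_i+1-\max_iU_i\big]=\frac2{n+1}.$$
Together with (1), this completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

The exponential bounds (4) and (5) imply that $K_n$ is stable under Hellinger perturbations.

**Proposition 10.** For $f_0,f\in\mathcal F$ and $n\ge2$,
$$K_n(f_0)\le C\Big\{K_n(f)+K_n(f)^{4/5}\big(nH^2(f_0,f)\big)^{1/5}\Big\}.$$

*Proof.* Put $\Delta=H^2(f_0,f)\le2$. We first show that for every integer $m\ge2$,
$$K_m(f_0)\le C\{K_m(f)+m\Delta\}.\tag{20}$$
Write $K^0=K_m(f_0)$, and let $c_*$ be the constant $c$ in (5). Let $\eta>0$ be a small universal constant. We may assume that
$$\Delta\le1,\qquad m\Delta\le c_*K^0/4,\qquad K_m(f)\le\eta K^0.$$
Indeed, (20) is immediate if any of these fails; for the first, use $K^0\le Cm$.

Consider the set of samples $E_0=\{mH^2(\hat f_m,f_0)>c_*K^0\}\subset\mathbb R^m$. By (5), $\mathbb P_{f_0}(E_0^c)\le Ce^{-cK^0}$. On $E_0$, the triangle inequality gives $mH^2(\hat f_m,f)\ge c_*K^0/4$. So (1) and (4), applied to $f$, give
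$$\mathbb P_f(E_0)\le\exp\{CK_m(f)-cK^0\}\le e^{-cK^0/2},$$
provided $\eta$ is small enough.

The Hellinger affinity of the two product laws is $(1-\Delta/2)^m$. Splitting it over $E_0$ and $E_0^c$ and using Cauchy–Schwarz gives
$$e^{-m\Delta}\le(1-\Delta/2)^m\le\mathbb P_{f_0}(E_0^c)^{1/2}+\mathbb P_f(E_0)^{1/2}\le Ce^{-cK^0}.$$
Hence $K^0\le C(1+m\Delta)$, which proves (20).

By (20) and Lemma 4(c), for $2\le m\le n$,
$$K_n(f_0)\le C(n/m)^{1/5}\{K_n(f)+m\Delta\}.$$
If $n\Delta\le K_n(f)$, take $m=n$. Otherwise take $m=\max\{2,\lceil K_n(f)/\Delta\rceil\}\le n$. Then $K_n(f)\le m\Delta\le K_n(f)+4\le CK_n(f)$, and the result follows. ∎

*Part (a).* Lemma 4(b) gives $K_n(f)\le Cn\rho_{n,k}$ for every $f\in\mathcal F^k$. Combine this with Proposition 10 and (3), and take the infimum over $f$. Inequality (6) then follows from Young's inequality, in the form $C\rho^{4/5}\Delta^{1/5}\le C^{5/4}\varepsilon^{-1/4}\rho+\varepsilon\Delta$.

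*Part (b).* By (3), it suffices to find $f\in\mathcal F^k$ with $K_n(f)\ge cn\rho_{n,k}$. If $k=1$ or $n<2^9$, the bound $K_n(f)\ge\log n$ is enough.

Suppose $k\ge2$ and $n\ge2^9k^5$. Let $J$ be the piecewise linear interpolant of $1+u(1-u)$ at the points $i/k$. Put $Q(u)=\int_0^udv/J(v)$, and let $f=J\circ Q^{-1}$ on $[0,Q(1)]$. This is a density with quantile function $Q$. Since $(\log f)'=J'\circ Q^{-1}$, it belongs to $\mathcal F^k$.

At each interior point $i/k$, the slope of $J$ drops by $2/k$, and $J\le5/4$. So $\nu$ has an atom of mass at least $1/k$ there. For each dyadic length $r$ with
$$(k^2/n)^{1/3}\le r\le\frac1{2k},$$
these atoms lie in $k-1$ distinct members of $\mathcal D$ of length $r$, all of which belong to $\mathcal A_n$. The number of such lengths is at least
$$\tfrac13\log_2(n/k^5)-2\ge\tfrac19\log_2(n/k^5).$$
Hence $K_n(f)\ge ck\log(e+n/k^5)$.

Finally, if $2^9\le n<2^9k^5$, apply the preceding cases with $k'=\lfloor(n/2^9)^{1/5}\rfloor$. Since $\mathcal F^{k'}\subset\mathcal F^k$, this gives $f\in\mathcal F^k$ with $K_n(f)\ge cn^{1/5}$.

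*Part (c).* Let $f\in\mathcal F$ satisfy $\mathrm{KL}(p,f)<\infty$. The Donsker–Varadhan variational inequality and (4) give
$$c\,\mathbb E_p\Lambda_n(f)\le n\,\mathrm{KL}(p,f)+\log\mathbb E_fe^{c\Lambda_n(f)}\le n\,\mathrm{KL}(p,f)+CK_n(f).$$
By absolute continuity, (1) also holds almost surely for a sample from $p$. Hence
$$H^2(\hat f_n,p)\le2H^2(\hat f_n,f)+2H^2(f,p)\le\frac{2\Lambda_n(f)}n+2\,\mathrm{KL}(p,f).$$
This proves the first inequality of (c). The second follows from Lemma 4(b). ∎

## 6. Proof of Corollary 3

The absolutely continuous part of $\nu$ has density $v=(|\phi''|/f^2)\circ Q$, so $\Omega(f)=\int_0^1v^{2/5}$.

Let $L_n(u)$ be the largest value of $1/|I|$ over $I\in\mathcal A_n$ containing $u$, and let $L_n(u)=0$ if there is no such $I$. Since $\#\mathcal A_n=\int\sum_{I\in\mathcal A_n}\mathbf 1_I/|I|$, we have
$$\int L_n\le\#\mathcal A_n\le2\int L_n.$$

An interval $I\in\mathcal D$ belongs to $\mathcal A_n$ exactly when $1/|I|\le n^{1/5}(\nu(I)/|I|)^{2/5}$. By the Lebesgue differentiation theorem, $\nu(I)/|I|\to v(u)$ as $I$ shrinks to $u$, for almost every $u$. At such points,
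$$\tfrac12v(u)^{2/5}\le\liminf_n n^{-1/5}L_n(u)\le\limsup_n n^{-1/5}L_n(u)\le v(u)^{2/5}.$$

Also $n^{-1/5}L_n\le(\nu^*)^{2/5}$, where $\nu^*(u)=\sup\{\nu(I)/|I|:u\in I\in\mathcal D\}$. On a root $V$, the dyadic maximal inequality gives $|\{u\in V:\nu^*(u)>y\}|\le\nu(V)/y$. Together with (9), this yields
$$\int_V(\nu^*)^{2/5}\le C|V|^{3/5}\nu(V)^{2/5}\le C|V|^{1/5}.$$
These bounds are summable over the roots, so $(\nu^*)^{2/5}$ is integrable. Fatou's lemma, in both directions, gives
$$\tfrac12\Omega(f)\le\liminf_n n^{-1/5}K_n(f)\le\limsup_n n^{-1/5}K_n(f)\le2\Omega(f).$$
Now apply (3). ∎
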